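\documentclass{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\newcommand{\eps}{\epsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\fL}{\mathfrak{L}}

\title{Polygon counting estimates and low degree polynomial partitioning}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
De Caen and Sz\'ekely conjectured that $n$ points and $m$ lines in the plane form $O(mn)$ triangles. Some loss is known to be necessary. We prove the conjecture with a loss of $(mn)^\eps$. More generally, for each $k \ge 3$ the number of $k$-gons is at most $C_{k,\eps}(mn)^{(k/3)+\eps}$, and the exponent $k/3$ is sharp whenever $n^{1/2} \le m \le n^2$. A variant of the argument bounds the sixth moment of the singular values of an incidence matrix. It follows that, for each $j \ge 2$, the largest number of cycles of length $3j$ in the unit distance graph of $n$ points in the plane is $n^{j+o(1)}$.
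\end{abstract}

\maketitle

In \cite{dCS}, de Caen and Sz\'ekely asked how many triangles can have their vertices among $n$ given points and their sides among $m$ given lines. They conjectured that the answer is $O(mn)$. Klav\'ik, Kr\'al' and Mach \cite{KKM} later found configurations that exceed this bound by a slowly growing factor, which left open whether the conjectured exponent is correct. In this paper we prove that it is.

Let $P$ be a set of $n$ points and $\fL$ a set of $m$ lines in $\RR^2$. The incidence graph joins $p \in P$ to $l \in \fL$ when $p \in l$. A \emph{$k$-gon} is a cycle of length $2k$ in this graph, so it has $k$ distinct vertices in $P$ and $k$ distinct sides in $\fL$. A triangle is a 3-gon. The conjecture was proposed as a strengthening of the Szemer\'edi--Trotter theorem.

\begin{theorem} \label{st} (\cite{SzTr}) The incidence graph has at most $C((mn)^{2/3} + m + n)$ edges.
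\end{theorem}

To see what is at stake, suppose that $m = n$ and that all degrees are about $n^{1/3}$, as in the extremal examples for Theorem \ref{st}. There are about $n^{7/3}$ ways to pick a point, two lines through it, and one more point on each of these lines. The conjecture predicts that only a fraction $n^{-1/3}$ of these choices can be completed by a third side. See \cite{FW} for more about the problem. All the earlier upper bounds that we know of exceed $n^2$ by a fixed power of $n$. Our main result removes this gap.

\begin{theorem} \label{triangles} For every $\eps > 0$ there is a constant $K(\eps)$ such that $n$ points and $m$ lines in $\RR^2$ form at most $K (mn)^{1+\eps}$ triangles.
\end{theorem}

We do not determine the exact size of the extra factor. For $m=n$ it is at least $c \log n$, as we check in Section \ref{examples}. The estimate for triangles leads to the right exponent for all polygons.

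\begin{theorem} \label{polygons} Let $k \ge 3$ and $\eps > 0$. Any $n$ points and $m$ lines in $\RR^2$ form at most $C_{k,\eps} (mn)^{(k/3)+\eps}$ $k$-gons. If $n^{1/2} \le m \le n^2$ and $n$ is large in terms of $k$, then some configuration forms at least $c_k (mn)^{k/3}$ of them.
\end{theorem}

The method also gives a bound that is sensitive to the degrees in the graph. Let $\Gamma$ be the graph of a strictly convex function $\RR \to \RR$. A \emph{$\Gamma$-graph} is a finite set $G$ of pairs $(p,q) \in \RR^2 \times \RR^2$ with $p - q \in \Gamma$. We regard it as a bipartite graph between the points $p$ and the curves $q + \Gamma$. The map $(x,y) \mapsto (x, y + x^2)$ turns non-vertical lines into translates of a parabola, so every subgraph of a point-line incidence graph is of this kind.

\begin{theorem} \label{sixth} Let $G$ be a $\Gamma$-graph, and let $\sigma_1 \ge \sigma_2 \ge \dots$ be the singular values of its incidence matrix. For every $\eps > 0$,
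$$ \sum_i \sigma_i^6 \le C_\eps |G|^\eps \sum_v \deg(v)^3, $$
where $v$ runs over the vertices on both sides of $G$.
\end{theorem}

The left-hand side counts closed walks of length six. The sum on the right counts, up to a constant, those that stay inside one star. If $G$ is $\Delta$-regular with $n$ vertices on each side, then the term $\sigma_1^6 = \Delta^6$ alone gives the Szemer\'edi--Trotter exponent $\Delta \le n^{(1/3)+o(1)}$. Here is an application.

\begin{theorem} \label{unit} Fix a strictly convex norm on $\RR^2$, such as the Euclidean norm, and fix $j \ge 2$. The unit distance graph of any $n$ points has at most $C n^{j+\eps}$ cycles of length $3j$, where $C$ depends on the norm, $j$ and $\eps > 0$. For large $n$, some set of $n$ points has at least $c_j n^j$ such cycles.
\end{theorem}

In the Euclidean case, the estimates for paths of Frankl and Kupavskii \cite{FK} give the bound $n^{j-1+\eps} u(n)$, where $u(n)$ is the largest number of unit distances among $n$ points. It is now known that $u(n) \ge n^{1+c}$ for infinitely many $n$ (see \cite{ABG}), so that bound is not sharp.

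The proof of Theorem \ref{triangles} follows the plan of Guth's paper \cite{G}, which builds on the polynomial partitioning of Guth and Katz \cite{GK} and on its low degree form due to Solymosi and Tao \cite{SoTa}. One partitions with a polynomial of low degree and applies induction in the cells. A cell need not inherit a non-concentration condition, so the objects that carry too many lines have to be accounted for again at each step. In \cite{G} these objects are surfaces. For us they are the points on more than $2m^{1/2}$ lines. Our degree $D$ will be a power of $\log(mn)$. It has to be low, because each step creates error terms of size about $D^2 mn$.

The new difficulty is that a triangle, unlike an incidence, does not belong to a cell. Its vertices usually lie in three different cells, and then the inductive hypothesis never sees it. We deal with this by replacing the number of triangles with a Schatten norm of the matrix that records which pairs of lines meet in $P$. This matrix is a sum of contributions from the individual cells, and we bound its norm by interpolation. One endpoint uses that two lines meet at most once. The other uses that a line enters few cells, and that the order in which two lines hit the boundary of a cell decides whether they cross inside it.

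The closest earlier results that we know concern additive energy. Cushman, Demeter and Wu \cite{CDW} proved that a finite set $X$ on a strictly convex curve has at most $C_\eps |X|^{3+\eps}$ solutions of $x_1+x_2+x_3 = x_4+x_5+x_6$, using an interlacing property. Theorem \ref{sixth} is an analogue without translation invariance, and their result suggested our approach. (It does not contain their theorem, since our loss depends on the size of the whole graph.) Jing and Wu \cite{JW} used polynomial partitioning to bound additive energy on surfaces. Estimating an $L^3$ norm by interpolation between $L^2$ and $L^\infty$ is familiar from the high-low method in decoupling \cite{GMW}.

\section{Background and notation}

We write $d(p)$ and $d(l)$ for degrees in the incidence graph. The vertices of a path are always distinct, and an $s$-path is a path with $s$ edges. We let $T(P,\fL)$ be the number of triangles and $\Pi(P,\fL)$ the number of 3-paths. The letters $C$ and $c$ stand for positive constants, not always the same.

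We use the partitioning theorem only in the plane.

\begin{theorem} \label{partition} (Theorem 4.1 in \cite{GK}) Given a finite set $S \subset \RR^2$ and an integer $D \ge 1$, there is a non-zero polynomial $F$ of degree at most $D$ such that each component of $\RR^2 \setminus Z(F)$ contains at most $C D^{-2} |S|$ points of $S$.
\end{theorem}

By Theorem \ref{st}, for $r \ge 2$ at most $C(m^2 r^{-3} + m r^{-1})$ points have degree at least $r$. The same holds with points and lines exchanged. We call a point a \emph{hub} if $d(p) > 2m^{1/2}$, and \emph{light} otherwise. Summing over dyadic values of $r$ gives
\begin{equation} \label{cubes}
\sum_{p \text{ light}} d(p)^2 (d(p)-1) \le C m^2 \log (2m).
\end{equation}
Now let $Q \subset P$ and $r \ge 2$. At most $C\min(m, |Q|^2 r^{-3}) + C|Q| r^{-1}$ lines of $\fL$ contain $r$ or more points of $Q$. So for any $J \ge 1$, another dyadic sum gives
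\begin{equation} \label{squares}
\sum_{l \in \fL, \ 2 \le |l \cap Q| \le J} |l \cap Q|^2 \le C \left( m^{1/3} |Q|^{4/3} + J |Q| \right).
\end{equation}

If $r > 2m^{1/2}$, then at most $2m/r$ points have degree at least $r$ (Proposition 2.2 in \cite{G}). Hence there are at most $m^{1/2}$ hubs. Let $h(l)$ be the number of hubs on $l$. Two hubs share at most one line, so $\sum_l h(l)(h(l)-1) \le m$. Since $h \le 1 + h(h-1)$, we get
\begin{equation} \label{hubs}
\sum_{p \text{ hub}} d(p) = \sum_l h(l) \le 2m, \qquad \sum_l h(l)^2 \le 3m.
\end{equation}
Dually, we call a line \emph{long} if $d(l) > 2 n^{1/2}$, and \emph{short} otherwise. There are at most $n^{1/2}$ long lines, and their degrees add up to at most $2n$.

\begin{lemma} \label{paths} If $m, n \ge 1$, then $\Pi(P,\fL) \le C mn \log^2(2mn)$.
\end{lemma}

\begin{proof} Write a 3-path as $l', p, l, q$. It is determined by $l'$, $p$ and $q$, so by (\ref{hubs}) at most $2mn$ paths have $p$ a hub. Dually, at most $2mn$ paths have $l$ long.

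Sort the other paths according to the powers of two $r, s \ge 2$ with $r \le d(p) < 2r$ and $s \le d(l) < 2s$. Let $n_r$ and $m_s$ count the light points and the short lines in these ranges. Then $n_r r^3 \le C m^2$ and $m_s s^3 \le C n^2$. By Theorem \ref{st}, the number of paths in this class is at most
$$ C rs \left( (n_r m_s)^{2/3} + n_r + m_s \right). $$
The first term is at most $C (n_r r^3 m_s s^3)^{1/3} (nm)^{1/3} \le C mn$. For the second, $n_r r \le (n \cdot n_r r^3)^{1/2} \le C m n^{1/2}$ and $s \le 2 n^{1/2}$. The third is symmetric to the second. There are at most $C\log^2(2mn)$ classes. \end{proof}

For a matrix $Y$ with singular values $\sigma_i(Y)$, the Schatten norms are $\|Y\|_t = (\sum_i \sigma_i(Y)^t)^{1/t}$. Thus $\|Y\|_\infty$ is the operator norm, and $\|Y\|_2^2$ is the sum of the squares of the entries. All our matrices are real, and $X \circ Y$ denotes the entrywise product.

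\begin{lemma} \label{factor} Let $Y_J$ be finitely many matrices indexed by $\fL \times \fL$. Let $u_J, v_J$ be functions on $\fL$ with $\sum_J u_J(l)^2 \le U$ and $\sum_J v_J(l)^2 \le U$ for every $l$. Then
$$ \Big\| \sum_J \diag(u_J) Y_J \diag(v_J) \Big\|_\infty \le U \max_J \|Y_J\|_\infty. $$
\end{lemma}

\begin{proof} For unit vectors $x$ and $y$ we have $|\langle Y_J (v_J x), u_J y \rangle| \le \|Y_J\|_\infty |v_J x| |u_J y|$. By Cauchy--Schwarz, $\sum_J |v_J x| |u_J y| \le U$. \end{proof}

The next lemma is the classical bound for triangular truncation (see \cite{KP}). We give the argument because we will adapt it to the boundary of a cell. In an ordered list, a \emph{dyadic block} consists of the entries whose positions lie in an interval $(a 2^b, (a+1) 2^b]$, with $a, b \ge 0$ integers. If the list has length $N$, then each entry lies in at most $C \log(2N)$ distinct blocks, and each interval is a disjoint union of at most $C \log(2N)$ blocks.

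\begin{lemma} \label{truncation} Let $\phi$ be a real function on $\fL$. Put $X(l,l') = 1$ if $\phi(l) > \phi(l')$, and $X(l,l') = 0$ otherwise. Then $\|X \circ Y\|_\infty \le C \log(2m) \|Y\|_\infty$ for every $Y$.
\end{lemma}

\begin{proof} List $\fL$ in increasing order of $\phi$, and let $u_J$ be the indicator function of the dyadic block $J$. For each $l'$, split the interval $\{ l : \phi(l) > \phi(l') \}$ into at most $C \log(2m)$ blocks. Put $v_J(l') = 1$ for these blocks and $v_J(l') = 0$ for the others. Then $X(l,l') = \sum_J u_J(l) v_J(l')$, and we apply Lemma \ref{factor} with every $Y_J$ equal to $Y$. \end{proof}

\section{A matrix norm for inductive purposes}

For $S \subset P$, let $B_S$ be the matrix indexed by $\fL \times \fL$ with $B_S(l,l') = 1$ if $l$ and $l'$ are distinct and meet at a point of $S$, and $B_S(l,l') = 0$ otherwise. The advantage of $B_S$ over $T(S,\fL)$ is that it is additive in $S$. The following lemma lets us pass between the two.

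\begin{lemma} \label{dictionary} We have
$$ 6 T(S,\fL) \le \|B_S\|_3^3 \le 6 T(S,\fL) + 2 \Pi(S,\fL) + \sum_{p \in S} d(p)^2 (d(p)-1). $$
\end{lemma}

\begin{proof} Write $B = B_S$. Three lines that meet pairwise in points of $S$ either form a triangle or pass through one point. Therefore
$$ \tr B^3 = 6 T(S,\fL) + \sum_{p \in S} d(p)(d(p)-1)(d(p)-2). $$
Let $B = B_+ - B_-$ be the spectral decomposition into positive and negative parts. Then $\|B\|_3^3 = \tr B^3 + 2 \tr B_-^3$, which gives the first inequality.

Let $E$ be the diagonal matrix with entries $|l \cap S|$. If $A$ is the incidence matrix of $\fL$ and $S$, then $B + E = A A^T$, which is positive semi-definite. So is $B^2 - B_-^2$. Hence
$$ \tr B_-^3 = - \tr (B_- B B_-) \le \tr (B_- E B_-) \le \tr (E B^2). $$
Finally,
$$ \tr (E B^2) = \sum_l |l \cap S| \sum_{p \in l \cap S} (d(p)-1) = \Pi(S,\fL) + \sum_{p \in S} d(p)(d(p)-1). $$
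Combining the three displays gives the second inequality. \end{proof}

The main result of this section says that the cells of a polynomial partition can be separated from one another at a cost of about $D$.

\begin{prop} \label{decouple} Let $\fL$ be a set of $m$ lines, let $S$ be a finite set of points, and let $D \ge 1$ be an integer. There are a non-zero polynomial $F$ of degree at most $D$ and disjoint open sets $O_i \subset \RR^2 \setminus Z(F)$ covering $S \setminus Z(F)$ with the following properties.
\begin{itemize}
\item Each set $S_i = S \cap O_i$ has at most $C D^{-2} |S|$ points.
\item Each line of $\fL$ meets at most $D+1$ of the sets $O_i$.
\item $\| \sum_i B_{S_i} \|_3^3 \le C D \log^2(2Dm) \sum_i \|B_{S_i}\|_3^3$.
\end{itemize}
\end{prop}

We first isolate the interpolation step, which is the usual Marcinkiewicz argument.

\begin{lemma} \label{interpolate} Let $M_i$ be matrices with entries in $\{0,1\}$ and with disjoint supports, and let $W > 0$. Suppose that for all matrices $Y_i$,
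\begin{equation} \label{endpoint}
\Big\| \sum_i M_i \circ Y_i \Big\|_\infty \le W \max_i \|Y_i\|_\infty.
\end{equation}
If $B_i = M_i \circ B_i$ for each $i$, then $\|\sum_i B_i\|_3^3 \le 24 W \sum_i \|B_i\|_3^3$.
\end{lemma}

\begin{proof} Let $B = \sum_i B_i$ and $\tau > 0$. Write $B_i = Y_i + Y_i'$, where $Y_i$ is the part of the singular value decomposition with singular values at most $\tau$. Then
$$ B = \sum_i M_i \circ Y_i + \sum_i M_i \circ Y_i'. $$
The first sum has operator norm at most $W\tau$. So if $B$ has $\nu(\tau)$ singular values larger than $2W\tau$, then the second sum has at least $\nu(\tau)$ singular values larger than $W \tau$. Because the supports are disjoint,
$$ \nu(\tau) (W\tau)^2 \le \sum_i \|Y_i'\|_2^2 = \sum_i \ \sum_{a : \, \sigma_a(B_i) > \tau} \sigma_a(B_i)^2. $$
We insert this in the identity $\|B\|_3^3 = 24 W^3 \int_0^\infty \tau^2 \nu(\tau) \, d\tau$. \end{proof}

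\begin{proof}[Proof of Proposition \ref{decouple}] We may assume that no line of $\fL$ is vertical. Take $F$ from Theorem \ref{partition}. We begin by shrinking its cells so that they have smooth boundaries.

Choose $R$ so that $S$ lies in the disk $|x| < R$, and put $g(x) = F(x)^2 (R^2 - |x|^2)$. Choose $\delta > 0$ smaller than all the values of $g$ on $S \setminus Z(F)$. We also require that $\delta$ is not a critical value of $g$ or of its restriction to a line of $\fL$, and is not the value of $g$ at a point where two lines of $\fL$ meet. These requirements exclude finitely many numbers.

Let the $O_i$ be the components of the bounded set $\{ g > \delta \}$. Each lies in one component of $\RR^2 \setminus Z(F)$, which gives the first property. The set $\{ g = \delta \}$ is a finite disjoint union of smooth closed curves, which we call ovals. Each oval borders exactly one $O_i$, and on one side only. A line of $\fL$ crosses the ovals transversally, in at most $2D+2$ points altogether. This gives the second property.

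Put $M_i(l,l') = 1$ if $l$ and $l'$ are distinct and meet in $O_i$, and $M_i(l,l') = 0$ otherwise. These matrices have disjoint supports, and $B_{S_i} = M_i \circ B_{S_i}$. Let $\Lambda = \log(2Dm)$. By Lemma \ref{interpolate}, it is enough to prove (\ref{endpoint}) with $W = C D \Lambda^2$.

Traverse each line from left to right. If $l$ crosses an oval at $z$, put $\eta_l(z) = 1$ if $l$ leaves a cell there, and $\eta_l(z) = -1$ if it enters one. Let $a_{l'}$ be the indicator function of the open half-plane above $l'$. Let $\Sigma(l,l') \in \{0, \pm 1\}$ be the sign of the slope of $l$ minus the slope of $l'$. Along $l$, the function $a_{l'}$ is constant except for a jump of $\Sigma(l,l')$ where the two lines cross. Summing its increments over the intervals of $l \cap O_i$, we find
\begin{equation} \label{boundary}
N_i(l,l') := \sum_{z \in l \cap \partial O_i} \eta_l(z) a_{l'}(z) = \Sigma(l,l') M_i(l,l').
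\end{equation}
In particular, $M_i = \Sigma \circ N_i$.

Orient each oval so that its cell is on the left. The oval passes from below $l$ to above $l$ at the points with $\eta_l = 1$, and from above to below at the points with $\eta_l = -1$. So the signs $\eta_l$ alternate around the oval. Their sum over any arc is $0$ or $\pm 1$, and their sum over the whole oval is $0$.

On each oval, list the points where it meets the lines of $\fL$, in order around the oval. The list has at most $(2D+2)m$ entries. For each dyadic block $J$ of this list, put
$$ u_J(l) = \sum_{z \in J \cap l} \eta_l(z) \in \{0, \pm 1\}. $$
Suppose that $l'$ meets the oval in $e \ge 1$ points. The entries strictly above $l'$ form at most $e+1$ intervals of the list, so we can split them into at most $C e \Lambda$ dyadic blocks. Put $v_J(l') = 1$ for these blocks, and $v_J(l') = 0$ for the other blocks of the oval. If $l'$ misses the oval, put $v_J(l') = 0$ for all its blocks. In that case $a_{l'}$ is constant on the oval, so the oval contributes nothing to (\ref{boundary}). We conclude that
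$$ N_i(l,l') = \sum_{J \subset \partial O_i} u_J(l) v_J(l'). $$

A line has at most $2D+2$ crossings with the ovals. So when we sum over the blocks of all the ovals, we get $\sum_J u_J(l)^2 \le C D \Lambda$ and $\sum_J v_J(l)^2 \le C D \Lambda$. We apply Lemma \ref{factor}, taking $Y_J = Y_i$ for $J \subset \partial O_i$, and obtain
$$ \Big\| \sum_i N_i \circ Y_i \Big\|_\infty \le C D \Lambda \max_i \|Y_i\|_\infty. $$
The matrix $\Sigma$ is a difference of two matrices of the type in Lemma \ref{truncation}. Taking the entrywise product with $\Sigma$ therefore costs another factor $C\Lambda$, and (\ref{endpoint}) follows. \end{proof}

\section{Proof of Theorem \ref{triangles}}

The proof is an induction on $N = mn$, and each step has three parts. We use duality to arrange that $m \le n$. We remove the hubs and count their triangles directly. Then we partition the light points and apply the inductive hypothesis in each cell. The first two parts are there to control the concurrent triples of lines in Lemma \ref{dictionary}. They must be repeated at every step, because a cell may have more lines than points, and a light point may become a hub for the lines of its cell.

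Fix $0 < \eps < 1$. We will choose $N_0$ large in terms of $\eps$, and we set $K = N_0^{1/2}$. If $N \le N_0$, then $T(P,\fL) \le \min(m,n)^3 \le N^{3/2} \le KN$. So suppose that $N > N_0$, and that the theorem holds for all smaller values of $mn$.

A point or line of degree at most one is in no triangle. If there is one, we delete it and use induction. Hence we may assume that all degrees are at least two, so that $n \le m^2$ and $m \le n^2$. Point-line duality preserves the incidence graph, so we may also assume that
\begin{equation} \label{range}
m \le n \le m^2.
\end{equation}
In this range $m^{1/2} \le n^{1/2} \le N^{1/3}$, and there are at most $C N^{2/3}$ incidences.

\subsection{Pruning the hubs}

\begin{lemma} \label{prune} If (\ref{range}) holds, then at most $CN$ triangles have a hub as a vertex.
\end{lemma}

\begin{proof} First we count the triangles with a hub $p$ and a long side $l$ through $p$. There are at most $m^{1/2}$ hubs and $n^{1/2}$ long lines, so Theorem \ref{st} leaves at most $C N^{1/3}$ choices for $(p,l)$. The vertex opposite $l$ lies on the side opposite $p$, and there are at most $C N^{2/3}$ choices for this incident pair. The two pairs determine the triangle.

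It remains to count the triangles in which both sides through a hub $p$ are short. Let $Q_p$ be the set of points of $P \setminus \{p\}$ on the short lines through $p$. The third side contains at least two points of $Q_p$. It misses $p$, so it contains at most $d(p)$ of them. By (\ref{squares}) and (\ref{hubs}), and since $|Q_p| \le n$, the number of these triangles is at most
$$ C \sum_{p \text{ hub}} \left( m^{1/3} |Q_p|^{4/3} + d(p) |Q_p| \right) \le C N^{1/3} \sum_{p \text{ hub}} |Q_p| + CN. $$
Next we use (\ref{squares}) with $Q = P$ and $J = 2n^{1/2}$. Together with (\ref{range}), it gives $\sum_{l \text{ short}} d(l)^2 \le C m^{1/3} n^{4/3}$. By Cauchy--Schwarz and (\ref{hubs}),
$$ \sum_{p \text{ hub}} |Q_p| \le \sum_{l \text{ short}} h(l) d(l) \le (3m)^{1/2} \left( C m^{1/3} n^{4/3} \right)^{1/2} \le C N^{2/3}. $$
So the second count is also at most $CN$. \end{proof}

\subsection{Closing the induction}

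Let $S$ be the set of light points. Put $\Lambda = \log N$ and $D = \lceil \Lambda^{2/\eps} \rceil$. If $N_0$ is large, then $D \le N$. Apply Proposition \ref{decouple} to $S$, and let $S_0 = S \cap Z(F)$. The cells are indexed by $i \ge 1$. By Lemmas \ref{prune} and \ref{dictionary},
\begin{equation} \label{split}
T(P,\fL) \le CN + \|B_S\|_3^3 \le CN + C \|B_{S_0}\|_3^3 + C D \Lambda^2 \sum_{i \ge 1} \|B_{S_i}\|_3^3.
\end{equation}

We start with $S_0$. At most $D$ lines lie in $Z(F)$, and their rows and columns hold at most $2Dm$ non-zero entries of $B_{S_0}$. Any other line contains at most $D$ points of $S_0$, all of them light, so its row has sum at most $2Dm^{1/2}$. It follows that
$$ \|B_{S_0}\|_2^2 \le 3 D m^{3/2}, \qquad \|B_{S_0}\|_\infty \le (2Dm)^{1/2} + 2Dm^{1/2}. $$
Since $m^2 \le N$, we obtain
\begin{equation} \label{wall}
\|B_{S_0}\|_3^3 \le \|B_{S_0}\|_\infty \|B_{S_0}\|_2^2 \le C D^2 N.
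\end{equation}

Now we turn to the cells. Let $\fL_i$ be the set of lines of $\fL$ that meet $O_i$, and let $N_i = |\fL_i| |S_i|$. The first two properties in Proposition \ref{decouple} give
$$ N_i \le C D^{-2} N, \qquad \sum_i N_i \le C D^{-1} N. $$
If $N_0$ is large, then $N_i < N$. Every line of $\fL$ through a point of $S_i$ belongs to $\fL_i$. So the inductive hypothesis and Lemma \ref{paths} give
$$ \sum_i T(S_i,\fL) \le K \sum_i N_i^{1+\eps} \le C K D^{-1-2\eps} N^{1+\eps}, \qquad \sum_i \Pi(S_i,\fL) \le C D^{-1} N \Lambda^2. $$
By (\ref{cubes}), the sum of $d(p)^2(d(p)-1)$ over all of $S$ is at most $C N \Lambda$. Lemma \ref{dictionary} now shows that
\begin{equation} \label{cells}
\sum_{i \ge 1} \|B_{S_i}\|_3^3 \le C K D^{-1-2\eps} N^{1+\eps} + C N \Lambda^2.
\end{equation}

We substitute (\ref{wall}) and (\ref{cells}) into (\ref{split}), and recall that $D^{2\eps} \ge \Lambda^4$. The result is
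$$ T(P,\fL) \le C_1 \Lambda^{-2} K N^{1+\eps} + C_1 D^2 \Lambda^4 N, $$
where $C_1$ is an absolute constant. We choose $N_0$ so that $C_1 \Lambda^{-2} \le 1/2$ and $C_1 D^2 \Lambda^4 \le N^\eps/2$ for all $N > N_0$. None of our conditions on $N_0$ involves $K$. Since $K \ge 1$, we get $T(P,\fL) \le K N^{1+\eps}$. This proves Theorem \ref{triangles}.

\section{Longer polygons}

In this section we prove Theorem \ref{polygons}, beginning with the upper bound. By duality we assume that $m \le n$. Put $\lambda = (mn)^{1/3}$, so that $m^{1/2} \le \lambda$. We write $a \lesssim b$ if $a \le C_{k,\eps} (mn)^\eps b$ for every $\eps > 0$.

Let $M(p,l)$ be the number of 3-paths from $p$ to $l$. The incidence graph has no 4-cycle, so two different 3-paths from $p$ to $l$ make up a triangle. By Theorem \ref{triangles} and Lemma \ref{paths},
$$ \|M\|_2^2 = \Pi(P,\fL) + 6 T(P,\fL) \lesssim \lambda^3. $$

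Write $k = 3j + s$ with $j \ge 1$ and $s \in \{0,1,2\}$. We cut a $k$-gon into one path of length $2s$ and $2j$ paths of length three. Suppose that the first path belongs to a given family of paths between points, and that $X(p,p')$ bounds the number of paths in the family from $p$ to $p'$. Then the number of such $k$-gons is at most
\begin{equation} \label{trace}
\tr \left( X (M M^T)^j \right) \le \|X\|_\infty \|M\|_2^{2j} \lesssim \|X\|_\infty \lambda^{k-s}.
\end{equation}
For a family of paths between lines we use $M^T M$ instead. So it is enough to find a bounded number of families with $\|X\|_\infty \lesssim \lambda^s$, such that each $k$-gon contains a path from one of them. For $s = 0$ we take $X$ to be the identity.

Suppose that $s = 1$. Let $B = B_S$, where $S$ is the set of light points. Theorem \ref{triangles}, Lemmas \ref{paths} and \ref{dictionary}, and (\ref{cubes}) give $\|B\|_\infty \le \|B\|_3 \lesssim \lambda$. If the polygon has a light vertex, we use $X = B$. Otherwise it contains a 2-path between hubs. We then use the matrix with entry $1$ at each pair of hubs and $0$ elsewhere, which has norm at most $m^{1/2}$. This settles the case $s=1$. In particular, there are $\lesssim \lambda^4$ 4-gons.

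Suppose that $s = 2$. If two consecutive vertices of the polygon are light, we use $X = B^2$. Otherwise the polygon contains a 4-path between two hubs, and we let $X$ count these paths. Then $\|X\|_2^2$ is the number of pairs of 4-paths
$$ p, l_1, q, l_2, p' \qquad \text{and} \qquad p, l_1', q', l_2', p' $$
in which $p$ and $p'$ are hubs. If $q = q'$, the two paths coincide, and there are at most $mn$ choices for $p, p', q$. If $q \ne q'$ and the four lines are distinct, we have a 4-gon, and there are $\lesssim \lambda^4$ choices. Neither $l_1$ nor $l_1'$ contains $p'$, so in the remaining case $q \ne q'$, and $l_1 = l_1'$ or $l_2 = l_2'$. If $l_1 = l_1'$, then $q, q', p'$ are the vertices of a triangle, and there are $\lesssim \lambda^3 m^{1/2} \le \lambda^4$ choices for this triangle and $p$. The case $l_2 = l_2'$ is symmetric. Hence $\|X\|_\infty \le \|X\|_2 \lesssim \lambda^2$, and (\ref{trace}) finishes the proof of the upper bound.

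\subsection{Examples} \label{examples}

The examples are the standard thin grids. Given integers $a \ge k$ and $b \ge 1$, take the integer points with $1 \le x \le a$ and $|y| \le kab$. Take the lines $y = sx + t$ with integers $|s| \le b$ and $|t| \le (k+1)ab$. There are at most $C_k a^2 b$ points and $C_k a b^2$ lines.

Choose distinct $x_1, \dots, x_k \in \{1, \dots, a\}$, and put $x_{k+1} = x_1$. Suppose that distinct integers $s_1, \dots, s_k \in [-b,b]$ satisfy
\begin{equation} \label{closeup}
\sum_{i=1}^k s_i (x_{i+1} - x_i) = 0.
\end{equation}
For each $y_1 \in \{1, \dots, ab\}$, the rule $y_{i+1} = y_i + s_i(x_{i+1} - x_i)$ defines a $k$-gon with vertices $(x_i,y_i)$. Each $k$-gon arises at most $2k$ times.

For fixed $x_i$, the linear form in (\ref{closeup}) takes at most $3kab$ values on $\{1, \dots, b\}^k$. Taking differences within its largest fiber, we get at least $b^{k-1}/(3ka)$ solutions in $[-b,b]^k$. All the coefficients are non-zero and $k \ge 3$, so at most $k^2 (2b+1)^{k-2}$ solutions have two equal entries. If $b/a$ is large in terms of $k$, we therefore get at least $c_k a^k \cdot b^{k-1} a^{-1} \cdot ab = c_k (ab)^k$ $k$-gons.

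By duality it is enough to treat $n \le m \le n^2$. Put $\alpha = (n^2/m)^{1/3}$ and $\beta = (m^2/n)^{1/3}$. Then $1 \le \alpha \le \beta$, $\alpha^2 \beta = n$ and $\alpha \beta^2 = m$. Take $b = \lfloor c_1 \beta \rfloor$ and $a = \max(k, \lfloor c_2 \alpha \rfloor)$, with $c_1$ small in terms of $k$, and $c_2$ small in terms of $k$ and $c_1$. For large $n$, the ratio $b/a$ is as large as we need, we use at most $n$ points and $m$ lines, and $ab \ge c_k (mn)^{1/3}$. This completes the proof of Theorem \ref{polygons}.

The same grid shows that Theorem \ref{triangles} fails with $\eps = 0$. Take $k = 3$ and $a = b$. The equation $uv = u'v'$ has at least $c a^2 \log a$ solutions in positive integers up to $a/3$, as one sees from $(u,u',v,v') = (ei,ej,fj,fi)$ with $i$ and $j$ coprime. Given a solution and positive integers $x_1, s_3 \le a/3$, put $x_2 = x_1 + u$, $x_3 = x_2 + u'$, $s_1 = s_3 + v$ and $s_2 = s_3 - v'$. Then (\ref{closeup}) holds. So $Ca^3$ points and lines can form $c a^6 \log a$ triangles.

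\section{Unit distances}

We first deduce Theorem \ref{unit} from Theorem \ref{sixth}, and then we prove Theorem \ref{sixth}.

Consider the unit distance graph of $n$ points in a strictly convex norm. We need two standard facts. Two vertices have at most two common neighbors. Also, the number of edges between two sets $V$ and $V'$ is at most $C((|V||V'|)^{2/3} + |V| + |V'|)$; see \cite{Sz, PS}. Hence at most $C(n^2 r^{-3} + n r^{-1})$ vertices have degree $d(v) \ge r$.

In this graph we call $v$ a hub if $d(v) > n^{1/2}$, and light otherwise. There are at most $C n^{1/2}$ hubs. Let $h(v)$ be the number of hubs adjacent to $v$. As in Section 1, the two facts give
$$ \sum_{v \text{ hub}} d(v) \le Cn, \quad \sum_v h(v)^2 \le Cn, \quad \sum_{v \text{ light}} d(v)^2 \le C n^{5/3}, \quad \sum_{v \text{ light}} d(v)^3 \le C n^2 \log (2n). $$
We now use $\lesssim$ to hide factors $C_\eps n^\eps$.

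\begin{lemma} \label{hexagons} The unit distance graph has $\lesssim n^2$ cycles of length six and $\lesssim n^2$ paths of length three.
\end{lemma}

\begin{proof} Let $A$ be the adjacency matrix of the graph induced on the light vertices. The unit circle of the norm is a disjoint union of finitely many arcs, each of which lies, after a rotation, on the graph of a strictly convex function on $\RR$. Sort the ordered pairs $(p,q)$ according to the arc that contains $p - q$. This writes $A$ as a sum of a bounded number of matrices covered by Theorem \ref{sixth}. Therefore $\|A\|_6^6 \lesssim n^2$. This bounds the 6-cycles with no hub, and it shows that $\|A\|_\infty^2 \lesssim n^{2/3}$.

For a hub $p$ and a light vertex $v$, let $g_p(v) \le 2$ be the number of their light common neighbors. The number of 6-cycles with exactly one hub is at most
$$ \sum_{p \text{ hub}} \langle A^2 g_p, g_p \rangle \le 2 \|A\|_\infty^2 \sum_{w \text{ light}} h(w) d(w) \lesssim n^{2/3} \cdot n^{1/2} \cdot n^{5/6} = n^2. $$

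Next consider a cycle $v_0, \dots, v_5$ with at least two hubs. If $v_0$ and $v_1$ are hubs, there are at most $C n^{2/3}$ choices for the edge $v_0 v_1$ and $C n^{4/3}$ for the edge $v_3 v_4$. If $v_0$ and $v_2$ are hubs, there are at most $C n^2$ choices for $v_0, v_2, v_4$. In both cases each remaining vertex has at most two choices. If $v_0$ and $v_3$ are hubs, they are joined by at most $2 \min(d(v_0), d(v_3))$ paths of length three. This case contributes at most $4 (\sum_{v \text{ hub}} d(v))^2 \le C n^2$ cycles.

Finally consider a path $v_0, v_1, v_2, v_3$. If $v_1$ is a hub, there are at most $Cn$ choices for $v_0 v_1$, then $n$ for $v_3$, and then two for $v_2$. The same bound holds if $v_2$ is a hub. If both are light, the inequality $2 d(v_1) d(v_2) \le d(v_1)^2 + d(v_2)^2$ bounds the count by $\sum_{v \text{ light}} d(v)^3$. \end{proof}

Let $M(v,w)$ be the number of 3-paths from $v$ to $w$. Such a path shares an inner vertex with at most eight paths from $v$ to $w$, and it forms a 6-cycle with each of the others. So Lemma \ref{hexagons} gives $\|M\|_2^2 \lesssim n^2$. For $j \ge 2$, the number of cycles of length $3j$ is at most $\tr M^j \le \|M\|_2^j \lesssim n^j$.

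For the lower bound, take distinct points $p_1, \dots, p_j$ at mutual distances less than $1/2$, and put $p_{j+1} = p_1$. For any $v$ on the unit circle about $p_i$, the unit circles about $v$ and $p_{i+1}$ meet at some point $w$. Each $w$ arises from at most two points $v$. So there are infinitely many 3-paths from $p_i$ to $p_{i+1}$ with disjoint interiors. Choose $\lfloor (n-j)/(2j) \rfloor$ of them for each $i$, keeping all the points distinct. Picking one path for each $i$ gives at least $c_j n^j$ cycles. This proves Theorem \ref{unit}.

\subsection{The proof of the sixth moment bound}

We follow the scheme of Section 3, alternating between the points and the curves. This time we only have to lower the degrees, and a partition by vertical lines is enough. That is why $\Gamma$ need not be algebraic.

Fix $0 < \eps < 1$. We may assume that $N = |G| \ge 2$. Put $\Lambda = \log(2N)$ and $D = N^{\eps/4}$. Consider all $\Gamma$-graphs $H$ with at most $N$ edges in which the points have degree at most $r$ and the curves have degree at most $t$. Let $\Phi(r,t)$ be the least constant such that $\|A_H\|_6^6 \le \Phi(r,t) |H|$ for all of them. Here $A_H$ is the incidence matrix, with rows indexed by the curves. The map $(p,q) \mapsto (-q,-p)$ shows that $\Phi(r,t) = \Phi(t,r)$. Clearly $\Phi(1,1) = 1$.

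\begin{lemma} \label{step} If $t \ge D$, then $\Phi(r,t) \le C \Lambda^8 \left( D \, \Phi(r, t/D) + t^2 \right)$.
\end{lemma}

\begin{proof} Let $H$ be as above, with no isolated vertices. Separate the distinct $x$-coordinates of its points by vertical lines, and add one more vertical line at each end. We choose these lines to avoid the intersection points of the curves. Grouping the resulting strips dyadically, we get at most $C\Lambda$ levels of vertical slabs. Level $0$ is a single slab, each slab splits into at most two slabs of the next level, and a slab of the last level contains just one of the $x$-coordinates.

Assign an edge $(p,l)$ of $H$ to the first level at which the slab containing $p$ holds at most $t/D$ neighbors of the curve $l$. There is such a level, because $l$ is the graph of a function and $t/D \ge 1$. Fix a level, and let $A$ be the matrix of the edges assigned to it. By the triangle inequality, it is enough to prove that
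\begin{equation} \label{onelevel}
\|A\|_6^6 \le C \Lambda^2 \left( D \, \Phi(r,t/D) + t^2 \right) |H|.
\end{equation}

For each slab $I$ of this level, let $A_I$ consist of the columns of $A$ whose points lie in $I$. Let $\fL_I$ be the set of curves with a non-zero row in $A_I$. Each curve $l$ belongs to at most $2D$ of the sets $\fL_I$. This is clear at level $0$. At any other level, $l \in \fL_I$ implies that the parent of $I$ holds more than $t/D$ neighbors of $l$, and there are at most $D$ such parents.

Let $B_I$ be $A_I A_I^T$ with its diagonal set to zero. Then $A A^T = E + \sum_I B_I$, where $E$ is diagonal and $\|E\|_3^3 \le t^2 |H|$. Passing to the diagonal of a matrix does not increase its Schatten norms, so $\|B_I\|_3 \le 2 \|A_I\|_6^2$. The rows of $A_I$ have sums at most $t/D$, and hence
$$ \sum_I \|B_I\|_3^3 \le 8 \, \Phi(r,t/D) |H|. $$

Put $M_I(l,l') = 1$ if $l$ and $l'$ are distinct curves of $\fL_I$ that meet in $I$, and $M_I(l,l') = 0$ otherwise. By strict convexity, the difference in height of two distinct translates of $\Gamma$ is either a non-zero constant or strictly monotone. So the $M_I$ have disjoint supports, and two curves meet in $I$ exactly when their order is different on the two sides of $I$. On $\fL_I \times \fL_I$ we thus have $M_I = (X - X') \circ (X - X')$, where $X$ and $X'$ are the matrices of Lemma \ref{truncation} for the heights of the curves on the two sides. It follows that $\|M_I \circ Y\|_\infty \le C \Lambda^2 \|Y\|_\infty$ for every $Y$.

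Now apply Lemma \ref{factor} to the matrices $M_I \circ Y_I$, with $u_I = v_I$ the indicator function of $\fL_I$. This gives (\ref{endpoint}) with $W = C D \Lambda^2$. By Lemma \ref{interpolate},
$$ \Big\| \sum_I B_I \Big\|_3^3 \le C D \Lambda^2 \, \Phi(r,t/D) |H|. $$
Since $\|A\|_6^6 = \|AA^T\|_3^3$, this proves (\ref{onelevel}). \end{proof}

Put $\phi_s = \Phi(D^s, D^s)$ for integers $s \ge 0$. Applying Lemma \ref{step} once in each variable gives $\phi_s \le C \Lambda^{16} (D^2 \phi_{s-1} + D^{2s+1})$ for $s \ge 1$. Since $\phi_0 = 1$, induction gives $\phi_s \le (C \Lambda^{16})^s D^{2s+1}$.

Let $G_s$ consist of the edges of $G$ for which the larger of the degrees of the two endpoints lies in $(D^{s-1}, D^s]$. Only the values $0 \le s \le 1 + 4/\eps$ occur. Moreover,
$$ |G_s| D^{2s} \le D^2 \sum_{(p,l) \in G} \left( \deg(p)^2 + \deg(l)^2 \right) = D^2 \sum_v \deg(v)^3. $$
Therefore $\|A_{G_s}\|_6^6 \le (C\Lambda^{16})^s D^3 \sum_v \deg(v)^3$. We have $D^3 = N^{3\eps/4}$ and $(C\Lambda^{16})^s \le C_\eps N^{\eps/4}$. Adding up the matrices $A_{G_s}$ with the triangle inequality proves Theorem \ref{sixth}.

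\end{document}
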